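\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[margin=24mm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\setenumerate{leftmargin=*,label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ag}{\widehat{\g}}
\newcommand{\ah}{\widehat{\h}}
\newcommand{\sla}[1]{\mathfrak{sl}_{#1}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\bg}{\bar{\gamma}}
\DeclareMathOperator{\ad}{ad}
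\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Sep}{Sep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The weight categories of admissible-level affine minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the abelian category of weight modules, with finite-dimensional weight spaces, of the simple affine vertex operator algebra $\mathsf{L}_{\kk}(\g)$, for every simple Lie algebra $\g$ and every admissible level $\kk$. Each block is the representation category of an explicit quiver with relations, whose vertices are chambers of a hyperplane arrangement. In particular, every irreducible has a projective cover of finite length, as conjectured by Arakawa, Creutzig and Kawasetsu.

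We then specialise to $\sla{3}$, where Kawasetsu, Ridout and Wood described the irreducibles, and compute the Loewy layers of all the projective covers. For $\sla{n}$ with $n\ge3$ and a level of denominator $\vv\ge2$, we find projectives that are not injective unless $(n,\vv)=(3,2)$. This disproves the conjectured equivalence between the principal block and that of an unrolled small quantum group, and rules out a rigid tensor structure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\g$ be a simple Lie algebra and let $\kk$ be an admissible level \cite{KW} that is not an integer. The modules of the minimal model $\mathsf{L}_{\kk}(\g)$ in category $\mathscr{O}$ are completely reducible \cite{Ara}, but they do not suffice for conformal field theory. Modular transformations and fusion lead to the larger category $\cW$ of weight modules with finite-dimensional weight spaces. It contains relaxed highest-weight modules, their spectral flows, and logarithmic modules, on which $L_0$ is not diagonalisable.

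The irreducible objects of $\cW$ are accessible through \cite{FT,Mat,Ara}, see \cite{AFR,KR}. For $\sla{3}$, Kawasetsu, Ridout and Wood \cite{KRW} listed them, identified their twists and computed the composition factors of the reducible members of the relaxed families. They used this to study modularity at $\kk=-\frac32$, a study since extended to all levels of denominator $2$ \cite{FRR}. The structure of the logarithmic modules was left open.

For $\sla{2}$, the abelian category $\cW$ was determined by Arakawa, Creutzig and Kawasetsu \cite{ACK}, and even its braided tensor structure is now known \cite{CL}. In higher rank, some logarithmic $\sla{3}$-modules have been constructed \cite{ACG} and there are conjectural Loewy diagrams for the projectives at $\kk=-\frac32$ \cite{CRR}. The general expectation is \cite[Conj.~1.1]{ACK}, which asserts the following for every principal admissible level.
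\begin{enumerate}[label=\textup{(C\arabic*)}]
\item Every irreducible in $\cW$ has a projective cover of finite length.
\item The principal block of $\cW$ is equivalent to that of the unrolled small quantum group of the Langlands dual of $\g$ at $e^{\pi i(\kk+h^\vee)}$.
\end{enumerate}
To our knowledge, neither part had been decided for any nonintegral level in rank greater than $1$.

\subsection{Results and outlook}

Our main result, Theorem~\ref{thm:main}, describes every block of $\cW$, for all $\g$ and all admissible $\kk$. Consider first a block containing a highest-weight module. The real affine roots $\gamma=\bg+n\delta$ that are \emph{not} integral for its weights define hyperplanes in $\h_{\RR}$. A module in the block is then the same as a finite-dimensional vector space $\bigoplus_A M_A$, graded by the chambers $A$ of this arrangement, together with operators $\xi_\gamma$ that cross the hyperplanes and satisfy
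\begin{equation}\label{eq:intro}
 \xi_\gamma\xi_{\gamma'}=\xi_{\gamma'}\xi_\gamma \quad\text{and}\quad \sum_\gamma \bg\,\xi_\gamma^2=0 .
\end{equation}
The nilpotent part of $L_0$ is $-\sum_\gamma \gamma(d)\,\xi_\gamma^2$. The other blocks are obtained by restricting the arrangement to an affine subspace. Thus the description in \cite{KRW} of the irreducibles and degenerations for $\sla{3}$ becomes a description of all modules and morphisms, in every type.

It follows that (C1) is true (Corollary~\ref{cor:proj}). Each projective cover is a quotient of a Stanley--Reisner ring by at most $\operatorname{rank}\g$ quadrics. For $\sla{3}$, we list the Loewy layers at all admissible levels (Propositions~\ref{prop:sl3hw} and~\ref{prop:sl3rel}). On the other hand, (C2) is false: it fails for $\sla{n}$, $n\ge3$, at every admissible level of denominator $\vv\ge2$, except possibly when $(n,\vv)=(3,2)$ (Theorem~\ref{thm:false}). The same theorem shows that the rigidity conjectured in \cite{KRW} for $\kk=-\frac32$ cannot extend to denominators greater than $2$.

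Relations of the form \eqref{eq:intro} are familiar from hypertoric category $\mathscr{O}$ \cite{BLPW}, and periodic arrangements occur in \cite{MW}. What is new here is that they govern affine vertex algebras, with arrangements that are usually not simple. Our tools are Mathieu's twisted localisation \cite{Mat}, a form of Arkhipov's twisting functor \cite{Ark} and Kostant's tensor product identity \cite{Kos}. We twist by nilpotent parameters in the spirit of \cite{Bei,GS}.

Our results concern the abelian structure only. We do not construct a tensor product or prove the Verlinde conjecture of \cite{KRW}. Nor do we decide (C2) for $(n,\vv)=(3,2)$ or outside type $\mathrm{A}$.

\subsection{Outline}

Section~\ref{sec:aff} collects the results that we quote and attaches a nilpotent central operator to each nonintegral root. In Section~\ref{sec:hw}, these operators bound the size of the injective modules in a highest-weight block. Twisted localisation shows that the bound is attained, and the relations \eqref{eq:intro} follow. Section~\ref{sec:all} reduces the remaining blocks to this case. Section~\ref{sec:sl3} treats the $\sla{3}$ minimal models and the counterexamples.

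\section{The affine Kac--Moody algebra $\ag$ and its weight modules}\label{sec:aff}

In this section, we fix conventions, state the known results on irreducible modules that we need and prepare the $\sla{2}$ calculations on which the rest of the paper depends.

\subsection{Weight modules and alcoves}

Let $\g$ have Cartan subalgebra $\h$. Set $\ag=\g[t,t^{-1}]\oplus\CC K\oplus\CC d$, $\ah=\h\oplus\CC K\oplus\CC d$ and $\UU=\UU(\ag)$. Fix an admissible level $\kk=-h^\vee+\frac{\uu}{\vv}$, with $\uu$ and $\vv$ coprime, and put $\VV=\mathsf{L}_{\kk}(\g)$. We assume that $\vv\ge2$, since the module category is semisimple when $\vv=1$. A $\VV$-module is a smooth level-$\kk$ $\ag$-module annihilated by the modes of the maximal ideal $\mathsf{I}$ of the universal affine vertex algebra. We always let $d$ act as $-L_0$.

A \emph{generalised weight module} is a $\VV$-module on which $\ah$ acts locally finitely, with finite-dimensional generalised weight spaces. It is a \emph{weight module} if $\h$ also acts semisimply. Let $\cG\supset\cW$ be the categories of such modules of finite length. We shall see in Proposition~\ref{prop:fg} that $\cW$ contains all finitely generated weight modules, so it is the category studied in \cite{ACK}. The nilpotent part $\nu(H)$ of $H\in\ah$ is a natural $\ag$-endomorphism. It vanishes on irreducibles.

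A real root $\gamma=\bg+n\delta$ defines an affine function $\gamma(x)=\bg(x)+n$ on $E=\h_{\RR}$, and the zero sets cut $E$ into \emph{alcoves}. We choose $\sla{2}$-triples $(e_\gamma,h_\gamma,f_\gamma)$ with $f_\gamma=e_{-\gamma}$. For $x\in E$, let $\mathfrak{l}_x$ be the kernel of $\ad(x+d)$ and let $\mathfrak{u}_x$ be the sum of its eigenspaces of positive eigenvalue. Then $\mathfrak{l}_x$ is finite-dimensional and reductive. Given an irreducible $\mathfrak{l}_x$-module $\DD$, we write $\LL_x(\DD)$ for the irreducible quotient of the module induced from $\mathfrak{l}_x\oplus\mathfrak{u}_x$. A module is \emph{$x$-bounded} if $\operatorname{Re}\mu(x+d)$ is bounded above on its weights $\mu$.

If $x$ lies in an alcove, then $\LL_x(\DD)$ is a \emph{highest-weight module for that alcove}. Weyl twists and spectral flows preserve $\VV$-modules and permute the alcoves transitively. Results on the usual highest-weight modules therefore hold for every alcove.

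\subsection{Twisted localisation}

Let $f=f_\gamma$. Its powers form an Ore set in $\UU$, so we have an exact functor $M\mapsto M_f=\UU[f^{-1}]\otimes_{\UU}M$. The kernel of $M\to M_f$ is the submodule on which $f$ is locally nilpotent. Hence $f$ is either injective or locally nilpotent on an irreducible module. If $f$ is bijective on $M$, then the \emph{twist} $M^\tau$ of \cite{Mat} is obtained by letting $y\in\UU$ act as
\begin{equation}\label{eq:twist}
 \sum_{j\ge0}\binom{\tau}{j}(\ad f)^j(y)\,f^{-j}.
\end{equation}
Here, $\tau$ is a complex number or a locally nilpotent endomorphism of $M$. Twisting replaces $H\in\ah$ by $H+\tau\gamma(H)$ and fixes every element that commutes with $f$. Twists compose additively, and $M^\tau\cong M$ for $\tau\in\ZZ$. If the $f_\sigma$, $\sigma\in\Sigma$, commute, then we similarly have $M_\Sigma$ and twists by $\tau\in\CC^\Sigma$.

\begin{lemma}\label{lem:loc}
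Localisations and twists of $\VV$-modules are $\VV$-modules.
\end{lemma}
\begin{proof}
They are smooth, because commuting a mode of $\g$ past $f^{\pm j}$ shifts its index by a bounded amount. The modes of $\mathsf{I}$ span a space of operators on $M_f$ on which $\ad f$ acts locally nilpotently, and they annihilate the image of $M$. If $a$ is such a mode and $w\in M_f$, then $f^paw=\sum_j\binom{p}{j}(\ad f)^j(a)f^{p-j}w$ vanishes for $p\gg0$. Thus $aw=0$. The operator $d+L_0$ commutes with $f$, so it also vanishes on $M_f$. In a twist, the action of $a$ or $d+L_0$ on a given vector is polynomial in $\tau$ and vanishes for $\tau\in\ZZ$. It is therefore zero.
\end{proof}

\subsection{Irreducible weight modules}

We rely on the following four results.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item \cite[Main Thm.]{Ara} The $\VV$-modules in category $\mathscr{O}$ are completely reducible. There are finitely many irreducible ones, and their highest weights satisfy $(\lambda+\rho)(h_\gamma)\notin\ZZ_{\le0}$ for all positive real roots $\gamma$.
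\item \cite[Thm.~3.4]{AvE} The centre of $\UU(\g)$ acts semisimply on every module over the Zhu algebra of $\VV$.
\item \cite{FT} Every irreducible weight module has the form $\LL_x(\DD)$, where $\DD$ has finite-dimensional weight spaces and all root vectors of $\mathfrak{l}_x$ act bijectively on $\DD$.
\item \cite[\S\S4--5]{Mat} For such a $\DD$, there is a basis $\Sigma$ of the root lattice of $\mathfrak{l}_x$, consisting of roots with commuting root vectors, such that $\DD\cong(\DD'_\Sigma)^\tau$ for some $\tau\in\CC^\Sigma$ and some irreducible highest-weight $\mathfrak{l}_x$-module $\DD'$.
\end{enumerate}
\end{theorem}
\noindent In (iii), the result of \cite{FT} holds at every nonzero level. It also allows the opposites of our parabolic subalgebras, but these do not give smooth modules.

Call $\gamma$ a \emph{dense root} of an irreducible $\LL$ if $e_\gamma$ and $f_\gamma$ act injectively, hence bijectively. For $\LL_x(\DD)$ as in (iii), these are the roots vanishing at $x$. Their common zero set $X\subseteq E$ is the \emph{flat} of $\LL$. The highest-weight modules are the irreducibles with $X=E$.

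By (iii), the conformal weights in each $\h$-weight space of $M\in\cG$ are bounded below. The contragredient of $M$, twisted by the Chevalley involution, is therefore an object $M^\vee\in\cG$. This duality preserves characters and highest-weight irreducibles, and it exchanges the actions of $e_\gamma$ and $f_\gamma$, up to scalars, by transposition.

\begin{lemma}\label{lem:split}
An extension $M\in\cG$ of two irreducibles splits if
\begin{enumerate}
\item they have different dense roots, or
\item they are highest-weight modules for the same alcove.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume that $f_\gamma$ is bijective on one factor and locally nilpotent on the other. Dualising if necessary, the first is the submodule. Then $M\to M_{f_\gamma}$ is a retraction onto it.

(ii) Take the standard alcove. If $\h$ is semisimple, replace $d$ by its semisimple part and apply Theorem~\ref{thm:known}(i). Otherwise, some $\nu(H)$ with $H\in\h$ is nonzero, so both factors have the same highest weight $\lambda$. The centre of $\UU(\g)$ acts on the generalised $\lambda$-weight space through the Harish-Chandra homomorphism. Since $\lambda+\rho$ is regular, the differentials at $\lambda$ of the Harish-Chandra polynomials span $\h$. Some central element thus acts nonsemisimply, contradicting Theorem~\ref{thm:known}(ii).
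\end{proof}

\subsection{Nonintegral roots and central operators}

Fix a real root $\gamma$, drop it from the notation for its triple and put $C=(h+1)^2+4fe$. Call an $\sla{2}$-module $M$ \emph{tame} if $h$ and $C$ act locally finitely, with joint eigenvalues of the form $\bigl(\mu,(\mu+1-2m)^2\bigr)$, $\mu\notin\ZZ$, $m\in\ZZ$. An object of $\cG$ is tame if $h$ has no integer eigenvalue and, on each composition factor, $e$ or $f$ is locally nilpotent.

The numbers $\mu+1-2m$ are nonzero and have distinct squares. So $C$ has a unique square root $s$, locally polynomial in $h$ and $C$, with these eigenvalues. It commutes with $\sla{2}$. Set $y=\frac12(h+1-s)$, let $M^m$ be its generalised eigenspace of eigenvalue $m\in\ZZ$ and let $N_\gamma$ be its nilpotent part. Then
\begin{equation}\label{eq:fe}
 fe=y(y-h-1)\quad\text{and}\quad ef=(y-1)(y-h),
\end{equation}
where the second factors are invertible. Hence $e\colon M^m\to M^{m+1}$ and $f\colon M^{m+1}\to M^m$ are bijective for $m\ne0$. Moreover, $fe|_{M^0}$ and $ef|_{M^1}$ are invertible multiples of $N_\gamma$. If $e$ is locally nilpotent, then $M^1=0$, so $M=\CC[f]\otimes M^0$ and $N_\gamma=0$. Likewise, $N_\gamma=0$ if $f$ is locally nilpotent. Replacing $\gamma$ by $-\gamma$ replaces $y$ by $1-y$, so $N_{-\gamma}=-N_\gamma$.

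\begin{lemma}\label{lem:central}
On $\ag$-modules that are tame for $\gamma$, the operator $N_\gamma$ is a natural $\ag$-endomorphism.
\end{lemma}
\begin{proof}
It is natural for maps of tame $\sla{2}$-modules. On $\CC^2\otimes M$, the Casimir is
\[
 C'=C+1+2\Omega,\qquad\text{where}\quad \Omega=\begin{pmatrix}h+1&2f\\2e&1-h\end{pmatrix}\quad\text{satisfies}\quad\Omega^2=C .
\]
Thus $\iota=\Omega s^{-1}$ is an involution commuting with $s$, and $C'=(s+\iota)^2$. It follows that $\CC^2\otimes M$ is tame, with square root $s+\iota$, so its operator $N_\gamma$ is $1\otimes N_\gamma$. By taking summands of tensor powers, the same holds for $Y\otimes M$ whenever $Y$ is finite-dimensional. Finally, $\ag$ is a sum of finite-dimensional $\sla{2}$-modules $Y$, and the action $Y\otimes M\to M$ is $\sla{2}$-linear.
\end{proof}

On tame $\ag$-modules with $e$ locally nilpotent, $f$ is injective and $R_\gamma M=M_f/M$ is an exact functor. The following property of this twisting functor is well known. Note that $R_\gamma M$ may have infinite-dimensional weight spaces.

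\begin{lemma}\label{lem:R}
If $M$ is irreducible, then so is $R_\gamma M$.
\end{lemma}
\begin{proof}
The $\sla{2}$-submodules of $M=\CC[f]\otimes M^0$ and those of $R_\gamma M=\bigoplus_{m\ge1}f^{-m}M^0$ both correspond to the $h$-stable subspaces of $M^0$. So $M'\mapsto R_\gamma M'$ is an isomorphism between the two lattices of $\sla{2}$-submodules. Commuting $f^{-j}$ past $\ag$ gives $R_\gamma(\ag M')\subseteq\ag R_\gamma M'$. If $R_\gamma M'$ is $\ag$-stable, then so is $M'$.
\end{proof}

\section{Highest-weight blocks}\label{sec:hw}

We now determine the blocks that contain a highest-weight module. We work in $\cG$, where the operators $N_\gamma$ are not constrained by any linear relation, and impose the semisimplicity of $\h$ at the end.

\subsection{Chambers and quivers}

Let $X$ be a real affine space and let $\Gamma$ be a family of nonzero affine functions on $X$, called \emph{walls}, whose zero sets are locally finite. Different walls may have the same zero set. The linear part of $\gamma$ is denoted by $\bg$. A \emph{chamber} is a component of the complement of the zero sets, and we identify it with its vector of signs. We assume that all chambers are bounded.

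Let $A^T$ be the result of reversing the signs of $A$ indexed by $T\subset\Gamma$. Let $\Sep(A,B)$ be the set of walls on which $A$ and $B$ differ. A finite set $T$ is a \emph{cube at $A$} if $A^{T'}$ is a chamber for all $T'\subseteq T$. We call $\gamma$ a \emph{side} of $A$ if $A^\gamma$ is a chamber.

\begin{lemma}\label{lem:cube}
$T$ is a cube at $A$ if and only if the $\bg$, $\gamma\in T$, are linearly independent and $T$ is the set of walls vanishing at some point of the closure $\overline{A}$.
\end{lemma}
\begin{proof}
Sufficiency is clear. Conversely, consider the convex set on which the walls outside $T$ have the signs of $A$. Its image under $(\gamma)_{\gamma\in T}$ is convex and meets every open orthant of $\RR^T$. The origin is therefore an interior point of this image.
\end{proof}

Consider finite-dimensional vector spaces $M=\bigoplus_AM_A$, graded by chambers, with commuting operators $\xi_\gamma$ such that $\xi_\gamma M_A\subseteq M_{A^\gamma}$. Here, $M_B=0$ if $B$ is not a chamber. Let $\Nil(X,\Gamma)$ be the category of those for which every $\xi_\gamma$ is nilpotent. Let $\Rep(X,\Gamma)$ be the category of those for which
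\begin{equation}\label{eq:lin}
 \sum_{\gamma\in\Gamma}\bg\,\xi_\gamma^2=0 .
\end{equation}
Replacing $\gamma$ by $-\gamma$ gives an equivalent category: negate $\xi_\gamma$ on the positive side of $\gamma$.

By commutativity, a monomial in the $\xi_\gamma$ annihilates $M_A$ unless its support is a cube at $A$. The universal object generated in degree $A$ that satisfies \eqref{eq:lin} is thus
\begin{equation}\label{eq:P}
 P_A=\frac{\CC[\xi_\gamma:\gamma\in\Gamma]}{\bigl\langle\text{monomials whose support is not a cube at $A$; components of }\textstyle\sum_\gamma\bg\,\xi_\gamma^2\bigr\rangle}.
\end{equation}
A monomial lies over the chamber $A^T$, where $T$ is the set of its odd exponents.

\begin{lemma}\label{lem:P}
$P_A$ is finite-dimensional and vanishes in degrees greater than $2\dim X$. It is the projective cover in $\Rep(X,\Gamma)$ of the one-dimensional object at $A$, and its radical layers are its homogeneous components. In particular, $\Rep(X,\Gamma)\subseteq\Nil(X,\Gamma)$.
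\end{lemma}
\begin{proof}
Suppose that the support $T$ of a monomial is a cube and that $\xi_\gamma$ has exponent at least $3$. By Lemma~\ref{lem:cube}, a component of \eqref{eq:lin} expresses $\xi_\gamma^2$ in terms of the $\xi_{\gamma'}^2$ with $\gamma'\notin T$. Substituting it enlarges the support. So $P_A$ is spanned by monomials with exponents at most $2$, supported on at most $\dim X$ of the finitely many sides of $A$. The rest follows from $\Hom(P_A,M)=M_A$.
\end{proof}

\subsection{Irreducibles and wall-crossing}

Fix a highest-weight $\VV$-module $\LL$, for some alcove. A real root $\gamma$ is \emph{integral} if the eigenvalues of $h_\gamma$ on $\LL$ are integers. Let $\Gamma$ consist of one root from each pair $\pm\gamma$ of nonintegral roots, regarded as functions on $E$. We change this choice of signs whenever convenient. If $\alpha$ is long, then $\alpha+n\delta$ and $\alpha+(n+1)\delta$ are not both integral, because $\kk\notin\ZZ$. The chambers of $(E,\Gamma)$ are therefore bounded.

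\begin{proposition}\label{prop:irr}
There is a family of mutually inequivalent irreducibles $\LL_A$, indexed by the chambers, that contains $\LL$ and has the following properties.
\begin{enumerate}
\item $\LL_A$ is a highest-weight module for every alcove in $A$.
\item For every real root $\sigma$, $f_\sigma$ is injective on $\LL_A$ if and only if $\sigma>0$ on $A$. Moreover, $\LL_A$ is $x$-bounded if and only if $x\in\overline{A}$.
\item Let $\gamma\in\Gamma$ be positive on $A$. Then $R_\gamma\LL_A$ has finite-dimensional weight spaces if and only if $\gamma$ is a side of $A$, in which case $R_\gamma\LL_A\cong\LL_{A^\gamma}$.
\item The $\LL_A$ are the irreducibles of a block $\cC$ of $\cG$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\rho_a=w\rho$ if the alcove $a$ is the image of the standard one under the affine Weyl element $w$. Take an irreducible $\VV$-module $\LL'$ with highest weight $\lambda$ and highest-weight vector $v$ for $a$. Let $\gamma$ be a simple root for $a$, and let $a'=s_\gamma a$, so that $\rho_{a'}=\rho_a-\gamma$.

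If $\gamma$ is integral, then $\lambda(h_\gamma)\in\ZZ_{\ge0}$ by Theorem~\ref{thm:known}(i). So $\LL'$ itself has highest weight $s_\gamma\lambda$ for $a'$. If $\gamma$ is nonintegral, then $f_\gamma^{-1}v$ is a highest-weight vector for $a'$ in $R_\gamma\LL'$, by weight considerations. By Lemmas~\ref{lem:loc} and~\ref{lem:R}, $R_\gamma\LL'$ is then an irreducible $\VV$-module of highest weight $\lambda+\gamma$. Thus $\lambda+\rho_a$ is reflected in the first case and unchanged in the second.

Start from $\LL$ and follow any gallery to an alcove $a$. The final $\lambda+\rho_a$ lies in a fixed orbit of the integral Weyl group. By Theorem~\ref{thm:known}(i), it is strictly dominant for the integral roots positive on $a$. It is therefore independent of the gallery. This defines the $\LL_A$, proves (i) and gives $R_\gamma\LL_A\cong\LL_{A^\gamma}$ for sides $\gamma$. Note that the family is determined by any of its members.

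If $\sigma<0$ on an alcove of $A$, then $f_\sigma$ is locally nilpotent on $\LL_A$. For nonintegral $\sigma$, $e_\sigma$ and $f_\sigma$ cannot both be locally nilpotent. This proves the first claim of (ii) for such $\sigma$, and the inequivalence of the $\LL_A$. If $x\in\overline{A}$, then $\LL_A$ is $x$-bounded by (i). If $x\notin\overline{A}$, then some wall $\gamma$ is positive on $A$ and negative at $x$, and the injectivity of $f_\gamma$ prevents $x$-boundedness. Finally, let $\sigma>0$ on $A$ be integral and suppose that $f_\sigma$ is locally nilpotent. The weights of $\LL_A$ are then $s_\sigma$-invariant, so $\LL_A$ is $s_\sigma x$-bounded for $x\in A$. This is impossible, since $s_\sigma x\notin\overline{A}$.

Now let $M\in\cG$ be a nonsplit extension between $\LL_A$ and an irreducible $\LL'$. By Lemma~\ref{lem:split}, $\LL'$ is a highest-weight module for the alcoves of a chamber $B\ne A$. By symmetry between the two families, we may assume that $\LL_A$ is the submodule. Let $\gamma\in\Sep(A,B)$ be positive on $A$. Then $f_\gamma$ is injective on $M$ and locally nilpotent on $\LL'$, so $M\subseteq(\LL_A)_{f_\gamma}$. Equality holds by Lemma~\ref{lem:R}, hence the weights of $M$ are invariant under translation by $\ZZ\gamma$.

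Suppose that there is a second wall $\gamma'\in\Sep(A,B)$. Choose $x\in A$ and $x'\in B$ at which $\gamma'/\gamma$ takes different values. Some $\eta\in\ZZ\gamma+\ZZ\gamma'$ is then positive at both $x$ and $x'$. The weights of $M$ are invariant under $\ZZ\eta$, which contradicts the $x$-boundedness of $\LL_A$ and the $x'$-boundedness of $\LL'$. So $B=A^\gamma$ and $\LL'\cong\LL_{A^\gamma}$. This proves (iv), because $(\LL_A)_{f_\gamma}$ does not split. Applying it to this module gives the rest of (iii).
\end{proof}

\subsection{Upper bounds}

Every $M\in\cC$ is tame for every wall, so it carries commuting nilpotent endomorphisms $N_\gamma$. Put $N_T=\prod_{\gamma\in T}N_\gamma$. We write $[M:B]$ for the multiplicity of $\LL_B$, this being $0$ if $B$ is not a chamber, and say that $B$ \emph{occurs} in $M$ if $[M:B]\neq0$.

\begin{lemma}\label{lem:upper}
Let $M\in\cC$. In (i), (ii) and (iv), assume that $M$ has socle $\LL_A$.
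\begin{enumerate}
\item If $\gamma\in\Sep(A,B)$, then $[M:B]\le[M:B^\gamma]$.
\item If every $N_\gamma$ vanishes on $M$, then $M$ is multiplicity-free.
\item If $B$ occurs in $N_\gamma M$, then $B^\gamma$ occurs in $M$.
\item If $B$ occurs in $N_TM$, then $T\cup\Sep(A,B)$ is a cube at $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $\gamma>0$ on $A$, so that $f_\gamma$ is injective on $M$. The layers of the filtration by the $\ker N_\gamma^j$ embed in $\ker N_\gamma$, so we may assume that $N_\gamma=0$. Then $e_\gamma M^0=0$, by \eqref{eq:fe}. Hence $M_+=\bigoplus_{m\le0}M^m$ is the submodule on which $e_\gamma$ is locally nilpotent, while $f_\gamma$ is locally nilpotent on $M/M_+$. The chambers occurring in $M_+$ and $M/M_+$ lie on the positive and negative sides of $\gamma$, respectively, and $M/M_+$ embeds in $R_\gamma M_+$. Now apply Lemma~\ref{lem:R} and Proposition~\ref{prop:irr}(iii).

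(ii) Pass to $M_+$ for each side of $A$ in turn. The result is a submodule containing all the factors $\LL_A$ and no others. It is irreducible by Lemma~\ref{lem:split}(ii). So $[M:A]=1$, and (i) applies.

(iii) There is a quotient $M'$ of $M$ with socle $\LL_B$ and $N_\gamma M'\ne0$, namely a minimal quotient in which $B$ occurs in the image of $N_\gamma$. Neither $e_\gamma$ nor $f_\gamma$ is locally nilpotent on $M'$. So some chamber separated from $B$ by $\gamma$ occurs in $M'$. Repeated use of (i) shows that $B^\gamma$ occurs.

(iv) By (i), all the $A^{S}$ with $S\subseteq\Sep(A,B)$ occur in $N_TM$. By (iii) and induction, all the $(A^S)^{T'}$ with $T'\subseteq T$ then occur in $M$.
\end{proof}

Let $I_A$ be the injective hull of $\LL_A$ among unions of modules in $\cC$, and put $\Lambda_{BA}=\Hom(I_A,I_B)$. Then $\dim\Hom(M,I_B)=[M:B]$. By Gabriel's theorem \cite[Ch.~IV]{Gab}, $M\mapsto\bigoplus_A\Hom(M,I_A)$ is an anti-equivalence from $\cC$ to the finite-dimensional continuous modules over $\bigoplus_{A,B}\Lambda_{BA}$. Our task is to compute this algebra.

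By Lemma~\ref{lem:upper}(iv), $N_\gamma$ vanishes on $I_A$ unless $\gamma$ is a side of $A$. Moreover, $\Lambda_{BA}$ is a module over
\[
 S_{BA}=\frac{\CC[\![N_\gamma:\gamma\text{ a side of }A]\!]}{\langle N_T: T\cup\Sep(A,B)\text{ is not a cube at }A\rangle}.
\]
This ring equals $S_{AB}$. It is zero unless $\Sep(A,B)$ is a cube at $A$, and otherwise it is local, with maximal ideal $\mathfrak{m}$ say. Let $I_A^0\subset I_A$ be the common kernel of the $N_\gamma$. By Lemma~\ref{lem:upper}, it is multiplicity-free and of finite length. If $I_A^0\subseteq Y\subset I_A$ and $Y$ has finite length, then
\[
 \Hom(Y,I_B)/\mathfrak{m}\Hom(Y,I_B)=\Hom(I_A^0,I_B)
\]
has dimension at most $1$. By Nakayama's lemma and completeness, $\Lambda_{BA}$ is a cyclic $S_{BA}$-module. It is generated by any element that is nonzero on $I_A^0$. As $I_B$ is injective, we also conclude that
\begin{equation}\label{eq:star}
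 \text{a generator of $\Lambda_{BA}$ is nonzero on a submodule $Y\subseteq I_A$ if and only if $B$ occurs in $Y$.}
\end{equation}

\subsection{Logarithmic modules}

We next construct enough modules to show that these bounds are sharp. Let $T=\{\gamma_1,\dots,\gamma_p\}$ be an ordered cube at $A$, with each $\gamma_i$ positive on $A$. Define $J_0=\LL_A$ and
\begin{equation}
 J_i=\Bigl((J_{i-1})_{f_{\gamma_i}}\otimes\CC[\tau_i^{\pm1}]\big/\tau_i\CC[\tau_i]\Bigr)^{\tau_i},\qquad J=J_p,
\end{equation}
where the twist is along $\gamma_i$. The chambers occurring in $J_{i-1}$ have $\gamma_i$ as a side and lie on its positive side. By Lemma~\ref{lem:loc} and Proposition~\ref{prop:irr}(iii), $J$ is thus a union of modules in $\cC$. The $\tau_i$ are commuting endomorphisms of $J$. The common kernel of the $\tau_i^n$ contains each $\LL_{A^{T'}}$, $T'\subseteq T$, with multiplicity $n^p$ and has no other factors.

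Twisting along $\gamma_i$ adds $\tau_i\gamma_i$ to $\nu$ and fixes the Casimir of $\gamma_i$. Before the last twist, $N_{\gamma_p}$ vanishes, because it vanishes on $J_{p-1}$. Therefore
\begin{equation}\label{eq:J}
 \nu=\sum_{i=1}^p\gamma_i\tau_i\quad\text{and}\quad N_{\gamma_p}=\tau_p\qquad\text{on $J$.}
\end{equation}

The common kernel $Y_A^T$ of the $\tau_i$ is an iterated localisation of $\LL_A$, so it has socle $\LL_A$. The $\gamma_i$ are linearly independent, so every submodule of $J$ is $\tau_i$-stable and, if nonzero, meets $Y_A^T$. We may thus regard $J$ as a submodule of $I_A$. Being multiplicity-free with an irreducible socle, $Y_A^T$ has no nonzero nilpotent endomorphisms. It is therefore the unique submodule of $I_A^0$ whose factors are the $\LL_{A^{T'}}$.

\begin{proposition}\label{prop:free}
$\Lambda_{BA}$ is a free $S_{BA}$-module of rank $1$, and $\nu=\sum_{\gamma\in\Gamma}\gamma N_\gamma$ on $\cC$.
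\end{proposition}
\begin{proof}
Let $T\supseteq\Sep(A,B)$ be a cube at $A$. The multiplicities above show that $\Hom(J,I_B)$ is free of rank $1$ over $\CC[\![\tau_1,\dots,\tau_p]\!]$. It is also a quotient of $\Lambda_{BA}$ on which $N_\gamma$ vanishes for $\gamma\notin T$, so it is cyclic over $S_T=\CC[\![N_\gamma:\gamma\in T]\!]$. These two actions commute and are both cyclic, so they have the same image. Thus $S_T$ surjects onto a power series ring in $p$ variables, and hence acts faithfully. This gives
\begin{equation}\label{eq:face}
 \Hom(J,I_B)=\Lambda_{BA}\big/\langle N_\gamma:\gamma\notin T\rangle\Lambda_{BA}\cong S_T .
\end{equation}
Since $S_{BA}$ embeds in the product of these $S_T$, it acts faithfully on $\Lambda_{BA}$.

The quotient in \eqref{eq:face} does not depend on the ordering of $T$. By \eqref{eq:J}, the $\tau_i$ act on it as the coordinates of $\nu$, so their actions do not depend on the ordering either. Placing $\gamma_i$ last gives $\tau_i=N_{\gamma_i}$. Thus $\nu-\sum_\gamma\gamma N_\gamma$ vanishes on every such quotient of $\Lambda_{AA}$, hence on $\Lambda_{AA}$, hence on $I_A$.
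\end{proof}

\subsection{The relations}

It remains to choose generators of the $\Lambda_{BA}$ that compose correctly.

\begin{lemma}\label{lem:comp}\leavevmode
\begin{enumerate}
\item If $\Sep(A,B')\subseteq\Sep(A,B)$ and the latter is a cube at $A$, then the composite of generators of $\Lambda_{B'A}$ and $\Lambda_{BB'}$ generates $\Lambda_{BA}$.
\item If $B=A^\gamma$ and $p$ generates $\Lambda_{BA}$, then there is a generator $q$ of $\Lambda_{AB}$ with $qp=N_\gamma$ and $pq=N_\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{eq:star}, $B'$ does not occur in the kernel of the first generator. By Lemma~\ref{lem:upper}(i), neither does $B$. So $B$ occurs in the image of $I_A^0$, and the composite is nonzero on $I_A^0$ by \eqref{eq:star}.

(ii) Take any generator $q$. If $\gamma\notin T$, then $p$ annihilates the module $J$ built from $T$. By \eqref{eq:face}, $qp=cN_\gamma$ for some $c\in S_{BA}$. Now build $J$ from $T=\{\gamma\}$ and let $Y\subset J$ be the kernel of $\tau_1^2$. Then $N_\gamma p(Y)\ne0$, so $A$ occurs in $p(Y)$ by Lemma~\ref{lem:upper}(iii). Hence $qp$ is nonzero on $Y$, which forces $c\notin\mathfrak{m}$. Replace $q$ by $c^{-1}q$. By symmetry, $pq=c'N_\gamma$. Comparing the two evaluations of $pqp$ gives $c'=1$, because $N_\gamma$ is not a zero-divisor in $S_{BA}$.
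\end{proof}

Fix a chamber $O$ and orient each \emph{edge} $\{A,A^\gamma\}$ away from $O$. For each oriented edge $e\colon A\to B$, choose $p_e\in\Lambda_{BA}$ and $q_e\in\Lambda_{AB}$ as in Lemma~\ref{lem:comp}(ii). A cube $\{\gamma,\gamma'\}$ defines a \emph{square} of edges. Let $A$ be its initial corner and $D$ its final one. Label the edges so that $a$ and $a'$ cross $\gamma$, $b$ and $b'$ cross $\gamma'$, and $a$ and $b$ start at $A$. By Lemma~\ref{lem:comp}(i), there is a unit $c\in S_{DA}$ such that the first of the following equations holds:
\begin{equation}\label{eq:square}
 p_{b'}p_a=c\,p_{a'}p_b,\qquad q_{a'}p_{b'}=c\,p_bq_a,\qquad p_aq_b=c\,q_{b'}p_{a'},\qquad q_bq_{a'}=c\,q_aq_{b'} .
\end{equation}
The others follow by composing with the $q_e$ on both sides and cancelling the non-zero-divisors $N_\gamma$ and $N_{\gamma'}$.

\begin{lemma}\label{lem:norm}
The $p_e$ may be chosen so that $c=1$ for every square.
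\end{lemma}
\begin{proof}
We first make each $c$ a constant. The functor $M\mapsto\Hom(M^\vee,I_A)^*$ is exact and takes the same values on irreducibles as $\Hom(-,I_A)$, so the two are isomorphic. Duality therefore induces bijections $*\colon\Lambda_{BA}\to\Lambda_{AB}$ that reverse composition. They fix the $N_\gamma$, because the Chevalley anti-involution fixes $h_\gamma$ and the Casimir of $\gamma$. Hence $p_e^*=\kappa_eq_e$ for units $\kappa_e$. Applying $*$ to the first equation of \eqref{eq:square} and comparing with the last gives $c^2=\kappa_a\kappa_{b'}/\kappa_b\kappa_{a'}$. Units of a complete local $\CC$-algebra have square roots. Replacing $p_e$ by $\kappa_e^{-1/2}p_e$, we obtain $c^2=1$, so $c=\pm1$.

From now on we only rescale by constants. For an edge $e\colon A\to B$ crossing $\gamma$, the map $p_e$ identifies $Y_A^{\{\gamma\}}/\LL_A$ with $\LL_B$. This defines a class $\varepsilon_e\in\Ext^1_{\UU}(\LL_B,\LL_A)$, computed among all $\UU$-modules, and rescaling $p_e$ rescales $\varepsilon_e$ inversely.

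For a square, put $Y=Y_A^{\{\gamma,\gamma'\}}$. By \eqref{eq:star} and Lemma~\ref{lem:upper}(i), $p_a$ maps $Y$ onto $Y_{A^\gamma}^{\{\gamma'\}}$, and similarly for $p_b$. So $Y/\LL_A$ is an extension of the head of $Y$ by $\LL_{A^\gamma}\oplus\LL_{A^{\gamma'}}$. The components of its class are the pullbacks of $\varepsilon_{b'}$ and $\varepsilon_{a'}$ along $p_{b'}p_a$ and $p_{a'}p_b$. The Yoneda product of the two successive classes of a three-step filtration vanishes. Hence
\begin{equation}\label{eq:yoneda}
 c\,\varepsilon_a\varepsilon_{b'}+\varepsilon_b\varepsilon_{a'}=0 .
\end{equation}

Let $e\colon A\to A^\gamma$ be an edge, with $\gamma>0$ on $A$, and suppose that $\gamma\in\Sep(A,B)$. Then $(\LL_B)_{f_\gamma}=0$. Since Ore localisation is flat, $\Ext^\bullet_{\UU}\bigl(\LL_B,(\LL_A)_{f_\gamma}\bigr)=0$. Multiplication by $\varepsilon_e$ is thus an isomorphism $\Ext^j_{\UU}(\LL_B,\LL_{A^\gamma})\to\Ext^{j+1}_{\UU}(\LL_B,\LL_A)$. By induction, $\Ext_{\UU}^{|\Sep(O,B)|}(\LL_B,\LL_O)$ is one-dimensional and is spanned by the product of the $\varepsilon_e$ along any shortest path from $O$ to $B$.

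Choose a basis vector $\zeta_B$ of each of these lines and a total order on $\Gamma$. Rescale each $p_e$, $e\colon A\to A^\gamma$, so that
\[
 \zeta_A\,\varepsilon_e=(-1)^{|\{\gamma'\in\Sep(O,A)\,:\,\gamma'<\gamma\}|}\,\zeta_{A^\gamma}.
\]
For every square, we then have $\zeta_A\varepsilon_a\varepsilon_{b'}=-\zeta_A\varepsilon_b\varepsilon_{a'}\ne0$. Equation~\eqref{eq:yoneda} now gives $c=1$.
\end{proof}

\begin{theorem}\label{thm:hw}
There is an equivalence $\cC\simeq\Nil(E,\Gamma)$ that sends $\LL_A$ to the one-dimensional object at $A$ and $\nu(H)$ to $\sum_\gamma\gamma(H)\xi_\gamma^2$, for all $H\in\ah$. It restricts to an equivalence $\cC\cap\cW\simeq\Rep(E,\Gamma)$.
\end{theorem}
\begin{proof}
Let $\xi_\gamma$ act by the $p_e$ and $q_e$ of the edges that cross $\gamma$. Then $\xi_\gamma^2=N_\gamma$. The $\xi_\gamma$ commute around squares by Lemma~\ref{lem:norm}. If $\{\gamma,\gamma'\}$ is not a cube at $A$, then both $\xi_\gamma\xi_{\gamma'}$ and $\xi_{\gamma'}\xi_\gamma$ vanish on $I_A$, by Proposition~\ref{prop:free}. The same proposition and Lemma~\ref{lem:comp}(i) show that the monomials in the $\xi_\gamma$ whose support is a cube at $A$ form a topological basis of $\bigoplus_B\Lambda_{BA}$. So the finite-dimensional continuous modules over $\bigoplus_{A,B}\Lambda_{BA}$ are exactly the objects of $\Nil(E,\Gamma)$. The equivalence is $M\mapsto\bigoplus_A\Hom(M^\vee,I_A)$. Finally, $\h$ acts semisimply if and only if $\nu(\h)=0$, which is \eqref{eq:lin}.
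\end{proof}

\section{The weight category}\label{sec:all}

In this section, we twist an arbitrary block of $\cW$ into a highest-weight block and identify its image. Projective covers are then immediate.

\subsection{Relaxed modules and finiteness}

\begin{lemma}\label{lem:relax}
Let $\LL=\LL_x(\DD)$, $\Sigma$ and $\tau$ be as in Theorem~\ref{thm:known}(iii) and (iv). Then $\LL\cong\bigl((\LL_A)_\Sigma\bigr)^\tau$ for a highest-weight $\VV$-module $\LL_A$ with $x\in\overline{A}$.
\end{lemma}
\begin{proof}
The $\VV$-module $\LL^{-\tau}$ contains $\DD^{-\tau}\supseteq\DD'$, and $\mathfrak{u}_x$ annihilates this subspace. A highest-weight vector of $\DD'$ is therefore a highest-weight vector for an alcove whose closure contains $x$. By Theorem~\ref{thm:known}(i), it generates an irreducible module $\LL_A$. As $\LL^{-\tau}$ is irreducible over the localisation of $\UU$ at $\Sigma$, it equals $(\LL_A)_\Sigma$.
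\end{proof}

\begin{lemma}\label{lem:length}
An $x$-bounded weight module whose weights lie in one coset of the root lattice of $\ag$ has finite length.
\end{lemma}
\begin{proof}
Each irreducible has finite multiplicity, so it is enough to show that only finitely many irreducibles $((\LL_A)_\Sigma)^\tau$ are $x$-bounded with weights in the given coset. For such a module, $\LL_A$ is $x$-bounded. It is thus a highest-weight module for one of the finitely many alcoves whose closure contains $x$. This leaves finitely many $\LL_A$, by Theorem~\ref{thm:known}(i). The roots in $\Sigma$ vanish at $x$, which leaves finitely many $\Sigma$. The coset then determines $\tau$ modulo $\ZZ^\Sigma$, up to finitely many choices.
\end{proof}

\subsection{Classification of blocks}

The blocks of $\Rep(X,\Gamma)$ are the connected components of the graph that joins each chamber $A$ to the chambers $A^\gamma$. Note that a hyperplane on which two or more walls vanish cannot be crossed.

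\begin{theorem}\label{thm:main}
Let $\g$ be simple and let $\kk$ be a nonintegral admissible level. Let $\LL=\LL_x(\DD)$ be an irreducible weight module with flat $X$, and let $\Gamma$ be the set of walls of a highest-weight module $\LL_A$ as in Lemma~\ref{lem:relax}. Let $\Gamma_X$ be the family of restrictions to $X$ of the walls that do not vanish identically on $X$.

Then the block of $\cW$ containing $\LL$ is equivalent to the block of $\Rep(X,\Gamma_X)$ containing the chamber of $x$. The equivalence sends $\LL$ to the one-dimensional object at this chamber.
\end{theorem}
\begin{proof}
Let $\cB$ be the block of $\LL$. By Lemma~\ref{lem:split}(i), its irreducibles all have flat $X$, so the $f_\sigma$ with $\sigma\in\Sigma$ act bijectively on its objects. Twisting by $-\tau$ is exact and fully faithful on such modules. It takes each $\LL_{x'}(\DD'')\in\cB$ to an $x'$-bounded weight module, which has finite length by Lemma~\ref{lem:length}. As it preserves indecomposability, it embeds $\cB$ in a single block, namely the block $\cC\cap\cW$ of $\LL_A$. Let $T$ be the set of walls that vanish on $X$, chosen to be positive on $A$.

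\emph{Step 1: $T$ is a cube at $A$, it has the same span as $\Sigma$, and $\Sigma$ lies in the cone that it generates.} The roots in $T$ are dense for $\LL$, so $\ch\LL^{-\tau}$ is invariant under translation by them. Suppose that $\ch\LL_B\le\ch\LL^{-\tau}$ coefficientwise and that $\gamma\in\pm T$ is positive on $B$. Each weight space of $(\LL_B)_{f_\gamma}$ is a direct limit of weight spaces of $\LL_B$ along a $\gamma$-string, so its character obeys the same bound. By Proposition~\ref{prop:irr}(iii), $B^\gamma$ is a chamber, and $\ch\LL_{B^\gamma}\le\ch\LL^{-\tau}$. Starting from $B=A$, we see that $T$ is a cube.

Near $x$, the chamber $A$ is the orthant on which $T$ is positive. Each $\sigma\in\Sigma$ vanishes at $x$ and is positive on $A$, by Proposition~\ref{prop:irr}(ii). It is thus a nonnegative combination of $T$. Conversely, $T$ lies in the span of $\Sigma$.

\emph{Step 2: the image of $\cB$.} Let $\cC^T\subseteq\cC\cap\cW$ consist of the modules on which $f_\gamma$ is bijective for all $\gamma\in T$. By Proposition~\ref{prop:irr}(ii) and duality, a root vector $f_\beta$ is bijective on $M\in\cC$ if and only if $\beta$ is positive on the chambers in the socle of $M$ and negative on those in its head. By Step~1, the $f_\sigma$ with $\sigma\in\Sigma$ are therefore bijective on $\cC^T$.

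Now let $M$ be in the image of $\cB$ and let $B$ occur in $M$. Then $\LL_B$ is $x'$-bounded for some $x'\in X$ at which only the walls in $T$ vanish. Near $x'$, $B$ is one of the orthants defined by $T$. Each $\gamma\in T$ has a positive coefficient in some $\sigma\in\Sigma$. So if $\Sigma$ is positive (negative) on $B$, then $T$ is positive (negative) on $B$. Hence $M\in\cC^T$.

\emph{Step 3: $\cC^T\simeq\Rep(X,\Gamma_X)$.} Apply Theorem~\ref{thm:hw} and write $M=M_+\oplus M_-$ according to the sign of $\gamma\in T$. The kernel of $\xi_\gamma\colon M_-\to M_+$ is a subobject and its cokernel is a quotient. The conditions on the socle and head therefore say precisely that this map is bijective. So $M\in\cC^T$ is supported on chambers at which $T$ is a cube. By Lemma~\ref{lem:cube}, those of them on which $T$ is positive correspond to the chambers of $(X,\Gamma_X)$.

Giving $M$ is then equivalent to giving its components on the latter chambers, with commuting operators $\xi_\gamma$, $\gamma\notin T$, and $z_\gamma=\xi_\gamma^2$, $\gamma\in T$, subject to
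\[
 \sum_{\gamma\in T}\bg\,z_\gamma+\sum_{\gamma\notin T}\bg\,\xi_\gamma^2=0 .
\]
The $\bg$ with $\gamma\in T$ form a basis of the linear forms that vanish on the directions of $X$. This relation thus determines the $z_\gamma$, and what remains of it is \eqref{eq:lin} for $(X,\Gamma_X)$.

\emph{Step 4.} By Step~3, each simple object of $\cC^T$ is bounded with respect to a point of $X$. By Step~2 and Lemma~\ref{lem:length}, twisting by $\tau$ then maps $\cC^T$ into $\cW$. It takes each block into a single block and is inverse to twisting by $-\tau$. So $\cB$ is equivalent to the block of $\cC^T$ containing $\LL^{-\tau}$. This object is simple in $\cC^T$ and contains $\LL_A$, so it corresponds to the chamber of $x$.
\end{proof}

\subsection{Projective covers}

\begin{corollary}\label{cor:proj}
Every irreducible $\LL\in\cW$ has a projective cover and an injective hull in $\cW$. The projective cover corresponds to the object \eqref{eq:P} for $(X,\Gamma_X)$, and its Loewy length is at most $2\dim X+1$. On the block of $\LL$, the Jordan blocks of $L_0$ have size at most $\dim X+1\le\operatorname{rank}\g+1$.
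\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:P} and duality. Twisting by complex numbers does not change $\nu$. By Theorem~\ref{thm:hw} and Step~3, the nilpotent part of $L_0$ is thus homogeneous of degree $2$ in the $\xi_\gamma$, $\gamma\notin T$.
\end{proof}

This proves (C1), once we check that requiring finite length is the same as requiring finite generation.

\begin{proposition}\label{prop:fg}
Every finitely generated weight module $M$ has finite length.
\end{proposition}
\begin{proof}
Let $M$ be generated by finitely many weight spaces, of total dimension $m$. Only finitely many irreducible subquotients of $M$ have one of these weights. If $P$ is the sum of their projective covers, then every finite-length quotient of $M$ is a quotient of $P^{\oplus m}$. So $M$ has a smallest submodule $M'$ of finite colength. It has no irreducible quotient, so it vanishes if it is finitely generated.

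By induction, it suffices to show that the kernel $Y'$ of a surjection $Y\to\LL_x(\DD)$ is finitely generated whenever the weight module $Y$ is. Let $w$ be a weight vector lifting a nonzero vector of $\DD$. Then $Y$ is generated by $w$ and finitely many elements of $Y'$. Let $Y''\subseteq Y'$ be generated by these elements and by the images of $w$ under a finite generating set of the Lie algebra $\mathfrak{u}_x$. Then $Y/Y''$ is generated by a $\mathfrak{u}_x$-invariant weight vector, so it has finite length by Lemma~\ref{lem:length}. Hence $Y'$ is finitely generated.
\end{proof}

\section{The $\sla{3}$ minimal models}\label{sec:sl3}

We now make Theorem~\ref{thm:main} explicit for $\g=\sla{3}$ and $\kk=-3+\frac{\uu}{\vv}$, before turning to (C2).

\subsection{Highest-weight blocks}

By \cite[Eq.~(4.1)]{KRW}, the $\h$-weights of a highest-weight module lie in $\mathsf{P}-\frac{\uu}{\vv}\mathsf{P}$, where $\mathsf{P}$ is the weight lattice. Up to a translation, its walls are therefore those of the vacuum module. In the coordinates $a=\alpha_1(x)$ and $b=\alpha_2(x)$, they are the lines on which one of $a$, $b$ and $a+b$ takes a value in $\ZZ\setminus\vv\ZZ$. In particular, the blocks do not depend on $\uu$.

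An integer point lies on no wall if $\vv$ divides both $a$ and $b$. It lies on two walls if $\vv$ divides exactly one of $a$, $b$ and $a+b$; we call it a \emph{double point}. Every other integer point lies on three walls. The chambers are hexagons, rhombi and triangles, made of $6$, $2$ and $1$ alcoves. Their closures contain $7$, $4$ and $3$ integer points, which by Proposition~\ref{prop:irr}(ii) are the positive-energy spectral flows pictured in \cite[Fig.~4]{KRW}. Two sides of a chamber form a cube exactly when they meet at a corner that is a double point. The degenerations into two and four highest-weight modules in \cite[\S4.5]{KRW} have the composition factors of the $Y_A^T$.

\begin{proposition}\label{prop:sl3hw}
If the chamber $A$ has $n$ sides, then the radical layers of the projective cover of $\LL_A$ are as follows.
\begin{center}
\begin{tabular}{c|l}
layer & composition factors\\ \hline
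$0$ & $\LL_A$\\
$1$ & $\LL_{A^\gamma}$, for each side $\gamma$\\
$2$ & $n-2$ copies of $\LL_A$, and $\LL_{A^{\{\gamma,\gamma'\}}}$ for each pair of sides meeting at a double point\\
$3$ & $\LL_{A^\gamma}$, for each side $\gamma$ whose two ends are double points\\
$4$ & $\LL_A$, if every corner of $A$ is a double point
\end{tabular}
\end{center}
\end{proposition}
\begin{proof}
Number the sides cyclically, take them to be positive on $A$ and put $z_i=\xi_{\gamma_i}^2$. We compute \eqref{eq:P} degree by degree, using the fact that consecutive $\bg_i$ are linearly independent. Degrees $0$, $1$ and $2$ are immediate. In degree $3$, the component over $A^{\gamma_i}$ is spanned by the products of $\xi_{\gamma_i}$ with $z_{i-1}$, $z_i$ and $z_{i+1}$, modulo \eqref{eq:lin}. It is one-dimensional if all three monomials survive and zero otherwise. In degree $4$, \eqref{eq:lin} kills the components over the opposite chambers. Over $A$, the relations are
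\begin{equation}\label{eq:deg4}
 \bg_{i-1}z_{i-1}z_i+\bg_iz_i^2+\bg_{i+1}z_iz_{i+1}=0 .
\end{equation}
They determine the $z_i^2$ and say that $\det(\bg_i,\bg_{i+1})z_iz_{i+1}$ is independent of $i$. This element vanishes exactly when some corner is not a double point.
\end{proof}

The vacuum module corresponds to the hexagon centred at the origin, whose corners are double points. Its projective cover thus has layers of lengths $1$, $6$, $10$, $6$ and $1$, for every $\vv\ge2$. Here $\gamma_i=\bg_i+\delta$ and $\bg_{i-1}+\bg_{i+1}=\bg_i$, so \eqref{eq:deg4} gives $z_iz_{i+1}=-z_i^2=z_1z_2$. The nilpotent part $-\sum_iz_i$ of $L_0$ therefore squares to $6z_1z_2\ne0$, and $L_0$ has Jordan blocks of size $3$.

For $\vv=2$, there are only hexagons and triangles, and all corners are double points. The projective cover attached to a triangle has layers of lengths $1$, $3$, $4$, $3$ and $1$. When $\kk=-\frac32$, the hexagons and triangles are assigned the dimensions $1$ and $3$ in \cite[\S5.5]{KRW}. Our projective covers then have dimensions $48$ and $24$, in agreement with the quantum group projectives of \cite{CRR}.

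\subsection{Semirelaxed and relaxed blocks}

\begin{proposition}\label{prop:sl3rel}
The irreducibles whose flat is a point are projective and injective. If the flat is a line, then the irreducibles of the block form a chain in which only neighbours admit extensions. This chain is infinite in both directions if $\vv=2$ and has at most three members if $\vv\ge3$. The projective cover of a member $\LL$ has $\LL$ in layer $0$ and its neighbours in layer $1$. If there are two neighbours, then it also has $\LL$ in layer $2$.
\end{proposition}
\begin{proof}
If $X$ is a point, then $\Rep(X,\Gamma_X)$ is the category of vector spaces. If $X$ is a line, then it is a wall, by Step~1 of the proof of Theorem~\ref{thm:main}. Up to symmetry, it is given by fixing $a\in\ZZ\setminus\vv\ZZ$. The chambers of $(X,\Gamma_X)$ are the unit intervals between integer values of $b$. One wall of $\Gamma_X$ vanishes at $b$ if $b\equiv0$ or $b\equiv-a\pmod\vv$, and two vanish otherwise. So every integer can be crossed when $\vv=2$, while no three consecutive integers can be crossed when $\vv\ge3$. The layers follow from \eqref{eq:P}.
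\end{proof}

\subsection{Injectivity and quantum groups}

\begin{theorem}\label{thm:false}
Let $\g=\sla{n}$, with $n\ge3$, and let $\kk$ be admissible with denominator $\vv\ge2$.
\begin{enumerate}
\item If $(n,\vv)=(3,2)$, then the projective and injective objects of $\cW$ coincide.
\item Otherwise, the principal block contains a projective that is not injective. It is then not equivalent to any block of finite-dimensional weight modules of an unrolled small quantum group, and $\cW$ admits no rigid $\CC$-linear monoidal structure.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) In a highest-weight block, $P_A$ is the quotient of the Stanley--Reisner ring of a cycle by a homogeneous system of parameters. This ring is Gorenstein \cite[Ch.~5]{BH}, so the socle of $P_A$ is its top-degree component $\LL_A$. Thus $P_A$ embeds in the injective hull $P_A^\vee$, and the two have the same length. In the semirelaxed blocks, $P_A\cong\CC[\xi,\xi']/\langle\xi\xi',\xi^2-\xi'^2\rangle$ likewise has socle equal to its head, and the same argument applies. The relaxed blocks are semisimple.

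(ii) An indecomposable injective has an irreducible socle. Let $n=3$ and $\vv\ge3$. The rhombus with corners $(1,0)$, $(1,1)$, $(2,0)$ and $(2,-1)$ is a chamber, and only its first and third corners are double points. By Proposition~\ref{prop:sl3hw}, its projective cover ends at layer $2$, which has length $4$.

Now let $n\ge4$. In the usual coordinates on $E$, the vacuum chamber $A$ is given by $|x_i-x_j|<1$. For each $i$, the walls $x_i-x_j=1$, $j\ne i$, form a cube $T_i$ at $A$. Let $\gamma\in T_i$ correspond to $j$. The walls in $T_i\setminus\{\gamma\}$ meet $\overline{A}$ in the segment $0\le x_i-x_j\le1$. The walls vanishing at one end are those of $T_i$. At the other end, $2(n-2)>n-1$ walls vanish, so they are linearly dependent. By Lemma~\ref{lem:cube}, the only cube strictly containing $T_i\setminus\{\gamma\}$ is $T_i$.

The squarefree monomial $\xi_{T_i}=\prod_{\gamma\in T_i}\xi_\gamma$ is nonzero in $P_A$. It is annihilated by the $\xi_{\gamma'}$ with $\gamma'\notin T_i$. For $\gamma\in T_i$, \eqref{eq:lin} expresses $\xi_\gamma^2$ in terms of the $\xi_{\gamma'}^2$ with $\gamma'\notin T_i$, and these annihilate $\xi_{T_i\setminus\{\gamma\}}$. So $\xi_\gamma\xi_{T_i}=0$ as well. The socle of $P_A$ therefore has length at least $n$.

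Finally, projectives are injective in any rigid abelian monoidal category. Indeed, tensoring with any object preserves projectives, so a dual $P^*$ of a projective $P$ is projective, being a summand of $P^*\otimes P\otimes P^*$. Every projective is thus the dual of a projective, hence injective. The finite-dimensional weight modules of an unrolled small quantum group form such a category, see \cite[\S2]{ACK}.
\end{proof}

For $\sla{3}$ and $\vv\ge3$, the modules with infinite-dimensional weight spaces constructed in \cite{ACG} were already expected to matter \cite{FRR}. Theorem~\ref{thm:false} shows that $\cW$ itself cannot be the rigid tensor category of these minimal models.

\end{document}
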